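# Stability of separating galaxies for the gravitational Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study solutions of the gravitational Vlasov–Poisson system that start near a sum of $N$ polytropic galaxies receding from each other. They stay near such a sum for all later times, and each galaxy acquires an asymptotic velocity. The perturbation need only be bounded, and small in the energy space. For equal masses any distinct velocities are allowed; for unequal masses the relative speeds must exceed an explicit threshold. The same orbital stability holds in $H^1$ for the gravitational Hartree equation and for all mass-subcritical pure power Schrödinger equations. We also show that every large solution of the Vlasov–Poisson system has a limiting distribution of asymptotic velocities.

The proof organizes the dynamics by asymptotic velocities, called asymptotic actions by Pausader, Widmayer and Yang. The generating functions of different actions are glued along interfaces selected by the solution itself, which avoid all concentrations of mass. This gives an almost monotonicity formula with no smallness assumption.

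## 1. Introduction

We investigate the long time behavior of a self-gravitating collisionless gas in $\mathbb R^3$ that consists of several galaxies. Its phase space density $f(t,x,v)\ge0$ solves

$$\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad U=-|x|^{-1}*\rho,\qquad \rho=\int f\,dv. \tag{1.1}$$

By a solution we mean a classical solution with nonnegative $C^1_c$ data. Such solutions are global [Pf, Sch]. They conserve the $L^p$ norms of $f$, the momentum $P$, and the energy

$$\mathcal H=\mathcal K-\mathcal W,\qquad \mathcal K=\frac12\iint|v|^2f\,dxdv,\qquad \mathcal W=\frac12\iint\frac{\rho(x)\rho(x')}{|x-x'|}\,dxdx'.$$

Fix $0<k<3/2$. For each $M>0$ there is a compactly supported radial steady state of mass $M$, the polytrope

$$Q_M=\big(E(M)-\tfrac12|v|^2-U_{Q_M}(x)\big)_+^k,\qquad E(M)<0.$$

It is orbitally stable [GR], and Galilean invariance sets it in motion. We ask whether a sum

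$$\mathcal R_z(x,v)=\sum_{j=1}^NQ_{M_j}(x-z_j,v-a_j) \tag{1.2}$$

of distant, receding galaxies keeps its shape forever.

**Remark 1.1.**

1. The same question arises for the solitons of the gravitational Hartree equation in $\mathbb R^3$,
$$i\partial_tu+\tfrac12\Delta u=Uu,\qquad U=-|x|^{-1}*\rho,\qquad\rho=|u|^2. \tag{1.3}$$
We treat both equations at once.
2. The main difficulty is that the force is attractive and binds arbitrarily small masses. The matter between the galaxies therefore need not disperse, however little of it there is.

### 1.1. Main results

We measure perturbations in the norm $\|f\|=\|(1+|v|^2)f\|_{L^1}+\|f\|_{L^{1+1/k}}$. Here is the stability theorem for (1.1). The version that includes the Schrödinger equations is Theorem 6.1.

**Theorem 1.2.** *Let $N\ge2$, $M_j>0$, $a_j\in\mathbb R^3$ and $E_j=E(M_j)$. Assume that*

$$\tfrac12|a_i-a_j|^2>|E_i-E_j|\qquad\text{for all }i\ne j. \tag{1.4}$$

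*For all $\varepsilon,L>0$ there is $\delta>0$ with the following property. Suppose that a solution of (1.1) satisfies, at some time $T\ge1/\delta$,*

$$\|f(T)\|_{L^\infty}\le L,\qquad\|f(T)-\mathcal R_z\|\le\delta,\qquad|z_j-Ta_j|\le\delta T .$$

*Then there are centers $z_j(t)$ such that for all $t\ge T$*

$$\|f(t)-\mathcal R_{z(t)}\|\le\varepsilon,\qquad|z_j(t)-ta_j|\le\varepsilon t,$$

*and the asymptotic velocities $\lim_{t\to\infty}z_j(t)/t$ exist.*

The second theorem has no assumption on size or symmetry. Let $\nu_t$ be the image of $\rho(t,x)\,dx$ under $x\mapsto x/t$.

**Theorem 1.3.** *Let $f$ be any solution of (1.1), of mass $M>0$.*

1. *As $t\to\infty$, $\nu_t$ converges weakly, together with its second moments, to a measure $\nu$ of mass $M$.*
2. *With $\mathcal K_\infty=\frac12\int|a|^2d\nu(a)$, we have*
$$\lim_{t\to\infty}\frac1t\int_0^t\mathcal W(s)\,ds=2(\mathcal K_\infty-\mathcal H).$$
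3. *If a closed set $S$ contains no atom of $\nu$, then $\int_{x/t\in S}|U|\rho\,dx\to0$. If $\nu$ has no atoms, then also $\iint|v-x/t|^2f\,dxdv\to0$.*

**Remark 1.4.**

1. For equal masses, (1.4) only says that the velocities are distinct.
2. Theorem 1.3 gives $\int a\,d\nu=P$ and $\mathcal K_\infty\ge\mathcal H$. If $\mathcal H>|P|^2/2M$, then $\nu$ is not a point mass, so the gas breaks up: for some $\delta>0$ and all large $t$, no ball of radius $\delta t$ carries more mass than $M-\delta$. If $\mathcal H<|P|^2/2M$, then $\mathcal K_\infty>\mathcal H$, so $\nu$ has an atom.
3. Theorem 1.3 also holds for (1.3) when $u(0)\in H^1$ and $xu(0)\in L^2$. The last integral is then replaced by $\|(i\nabla+x/t)u\|_{L^2}^2$.

#### 1.1.1. Prior work

The orbital stability of one galaxy is well understood; see Guo and Rein [GR], Lemou, Méhats and Raphaël [LMR], and the survey [Re]. Rotating configurations of several galaxies were constructed in [CdPD]. For (1.3), Krieger, Martel and Raphaël [KMR] constructed two-soliton solutions, and Wu [Wu] constructed multi-solitons. We know of no earlier result on the stability of such configurations for all future times, for either equation.

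The closest stability theorem is that of Martel, Merle and Tsai [MMT], for nonlinear Schrödinger equations in dimensions $d\le3$. They combine the energy with almost monotone localized momenta, under a speed condition of the type (1.4). Their monotonicity formula requires the nonlinearity to be flat at zero, which excludes the mass-subcritical pure powers and does not cover (1.3). Flatness, together with spectral hypotheses, also enters the asymptotic stability results [Pe, RSS]. The cubic equation on the line is covered by integrability [KT].

Long time asymptotics for the Vlasov–Poisson system are known for small data [IPWW], under an assumption of field decay [Pa], near a repulsive point charge [PWY], and for radial unbound gas near an attractive point mass [KW]. Xie [Xi] recently proved large data modified scattering for the Hartree equation with repulsive self-interaction.

For general large solutions of (1.1), the condition $\mathcal H>|P|^2/2M$ was known to force quadratic growth of the variance [DSS]; see [CCSS] for the various notions of dispersion. Growth of the variance alone does not imply that a positive mass escapes. Theorem 1.3 is a continuum counterpart of the existence of asymptotic velocities for finitely many bodies [MS, De].

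### 1.2. Asymptotic actions without integrability

*Brief overview.* Pausader, Widmayer and Yang [PWY] label each trajectory by its asymptotic velocity $a$, which they call the asymptotic action. They obtain these labels from generating functions, which solve a Hamilton–Jacobi equation and are glued along a hypersurface. Matter with different actions separates linearly in time, and the distribution of actions converges weakly. Their construction uses the integrability of the Kepler flow. That is not available here, but the labels can be kept, and the generating functions and the gluing below loosely resemble theirs.

#### 1.2.1. Generating functions

To the $j$-th galaxy we attach

$$S_j=a_j\cdot x-t\big(\tfrac12|a_j|^2-E_j\big),\qquad\partial_tS_j+\tfrac12|\nabla S_j|^2=E_j .$$

Condition (1.4) says exactly that, for each $j$, the function $S_j$ is strictly the largest along the ray $x=ta_j$. We glue the $S_j$ by a smoothed maximum $\Psi=t\varphi(x/t)$, with $\varphi$ convex, and consider

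$$B_\varphi(t)=\frac d{dt}\int\Psi\rho\,dx=\iint\big[\varphi(y)+\nabla\varphi(y)\cdot(v-y)\big]f\,dxdv,\qquad y=\frac xt .$$

Along a free trajectory with action $a$, the bracket increases to $\varphi(a)$. Near a galaxy it is affine in $v$ and independent of $x$, so the internal forces cancel.

#### 1.2.2. Selection of the interfaces

A small bound clump in the gluing region contributes a negative force term of order $1/t$ to $B_\varphi'$. This is not integrable in time.

We therefore shrink the gluing region to width $t^{2/3}$, perturb the constants $E_j$, and maximize $\int\Psi\rho$ over these perturbations with a quadratic penalty. At a maximizer the gluing region carries mass $O(t^{-1/3})$, and the force across it is integrable. The maximizer may jump in time. This does no harm, because taking a maximum preserves lower bounds on second derivatives. The outcome is that every solution satisfies

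$$B_\varphi(t)\ge B_\varphi(T)-CT^{-1/78},\qquad t\ge T\ge1 .$$

Smoothed maxima of this kind go back to Graf [Gr] and Yafaev [Ya] in $N$-body scattering, where the possible clusters are known in advance. The penalized maximum is a sup-convolution [LL]. The new step is to use it to locate interfaces that carry little mass.

#### 1.2.3. Stability

We then follow the scheme of [MMT]. We subtract $B_\varphi$ from a conserved energy, and vary the $E_j$ to control the exchange of mass. The Hamilton–Jacobi equation, with $E_j<0$, assigns a positive cost to each unit of mass outside the galaxies.

### 1.3. Further remarks and perspectives

1. Slowly separating galaxies of unequal masses are not covered, and we do not know whether (1.4) can be removed.
2. All the galaxies must be ground states of the same functional.
3. We do not prove that the individual galaxies relax to steady states.
4. Theorem 1.3 concerns the distribution of $x/t$. It does not assert convergence along each characteristic.

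### 1.4. Organization of the paper

Section 1.5 puts (1.1) and (1.3) in a common form. Section 2 constructs the generating functions, and Section 3 proves almost monotonicity. Theorem 1.3 is proved in Section 4. Sections 5 and 6 establish stability. Appendix A treats power nonlinearities.

**Notation.** We write $\rho(\Omega)=\int_\Omega\rho\,dx$ and $y=x/t$. Implicit constants may depend on the bound $C_*$ in (1.6) and on the fixed parameters, but never on time.

### 1.5. Reduction to the moment equations

Let $w$ stand for $f$ or $u$. We define

$$J=\int vf\,dv,\quad\Pi=\int v\otimes v\,f\,dv,\quad\hbar=0\qquad\text{for (1.1)},$$

$$J=\operatorname{Im}(\bar u\nabla u),\quad\Pi=\operatorname{Re}(\nabla u\otimes\nabla\bar u),\quad\hbar=1\qquad\text{for (1.3)}.$$

In both cases $\mathcal K=\frac12\int\operatorname{tr}\Pi$. The matrix $\mathbf T=\begin{pmatrix}\rho&J^{\top}\\J&\Pi\end{pmatrix}$ is nonnegative, since its quadratic form at $(\tau,\xi)$ is $\int(\tau+\xi\cdot v)^2f\,dv$ or $|\tau u-i\xi\cdot\nabla u|^2$. For the global $H^1$ theory of (1.3), including persistence of finite variance, see [Ca].

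#### 1.5.1. Conservation laws

The Hardy–Littlewood–Sobolev and Hölder inequalities give, for $g\ge0$,

$$\iint\frac{g(x)g(x')}{|x-x'|}\,dxdx'\lesssim\|g\|_{L^{6/5}}^2\le\|g\|_{L^1}^{7/6}\|g\|_{L^{5/3}}^{5/6}. \tag{1.5}$$

By the standard interpolation inequalities, $\|\rho\|_{L^{5/3}}^{5/3}$ is bounded by a multiple of $\|f\|_{L^\infty}^{2/3}\mathcal K$ or $\|u\|_{L^2}^{4/3}\mathcal K$. Hence $\mathcal W\lesssim\mathcal K^{1/2}$, and conservation of energy yields

$$\sup_t\big(\|\rho\|_{L^1}+\|\rho\|_{L^{5/3}}+\mathcal K+\mathcal W\big)\le C_*. \tag{1.6}$$

Here $C_*$ depends only on upper bounds for the mass, the energy and, for (1.1), $\|f\|_{L^\infty}$.

#### 1.5.2. The virial identity

The moments satisfy

$$\partial_t\rho+\operatorname{div}J=0,\qquad\partial_tJ+\operatorname{div}\Pi=\tfrac{\hbar^2}4\nabla\Delta\rho-\rho\nabla U.$$

Assume that the solution has finite variance. Let $\Psi(t,x)$ be smooth, with all derivatives of positive order bounded on compact time intervals. Then

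$$\frac d{dt}\int\Psi\rho=\int(\partial_t\Psi\,\rho+\nabla\Psi\cdot J),$$

$$\frac{d^2}{dt^2}\int\Psi\rho=\int\nabla^2_{t,x}\Psi:\mathbf T-\frac{\hbar^2}4\int\Delta^2\Psi\,\rho-\mathcal F[\Psi], \tag{1.7}$$

where

$$\mathcal F[\Psi]=\frac12\iint\big(\nabla\Psi(x)-\nabla\Psi(x')\big)\cdot\frac{x-x'}{|x-x'|^3}\,\rho(x)\rho(x')\,dxdx' .$$

These identities also hold for $\Psi=|x|^2/2$.

## 2. Analysis of the generating functions

### 2.1. Gluing

Fix $N\ge2$ and an even probability density $\pi\in C_c^\infty((-1,1)^N)$. For $s\in\mathbb R^N$ and $\ell\ge0$, set

$$G(s,\ell)=\int\max_j(s_j+\ell\vartheta_j)\,\pi(\vartheta)\,d\vartheta .$$

Let $\operatorname{gap}(s)\ge0$ be the difference between the two largest entries of $s$.

**Lemma 2.1.** *The function $G$ is convex and $1$-homogeneous in $(s,\ell)$. It is $1$-Lipschitz in $s$ for the sup norm, and $\max_js_j\le G\le\max_js_j+\ell$. Moreover, for $\ell>0$:*

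1. *$G$ is smooth, and $|\partial^\alpha_{s,\ell}G|\lesssim_\alpha\ell^{1-|\alpha|}$ for $|\alpha|\ge1$.*
2. *If $s_j\ge s_i+2\ell$ for all $i\ne j$, then $G(s,\ell)=s_j$.*
3. *For $b>0$, with $e_j$ the standard basis vectors,*
$$\sum_j\big[G(s+be_j,\ell)+G(s-be_j,\ell)-2G(s,\ell)\big]\ge\big(b-\operatorname{gap}(s)-2\ell\big)_+ .$$

*Proof.* The first assertions and (2) follow from the definition, because $\pi$ has mean zero.

For (1), write $G$ as the integral of $\max_js'_j$ against the kernel $\ell^{-N}\pi((s'-s)/\ell)$. A derivative of order $|\alpha|\ge1$ of this kernel has mean zero and $L^1$ norm $O(\ell^{-|\alpha|})$. On its support the maximum oscillates by $O(\ell)$.

For (3), the second difference of the maximum in the direction $e_j$ equals $(b-|s_j-\max_{i\ne j}s_i|)_+$. Keep only the index $j$ of a largest entry of $s$, and evaluate at $s+\ell\vartheta$. The absolute value is then at most $\operatorname{gap}(s)+2\ell$. ∎

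By a *glued function* we mean a function

$$\varphi(y)=G\big((a_j\cdot y+c_j)_{j\le N},\,h\big),\qquad a_j\in\mathbb R^3,\quad c_j\in\mathbb R,\quad h\ge0. \tag{2.1}$$

For such a function, $t\varphi(x/t)=G((a_j\cdot x+c_jt)_j,ht)$ is convex in $(t,x)$.

### 2.2. A Hamilton–Jacobi inequality

**Lemma 2.2.** *Assume (1.4) and $E_j<0$. There are $\eta,r,c_0>0$ such that the balls $B(a_j,3r)$ are disjoint and the following holds. For every $\theta\in\{-\eta,\eta\}^N$, the function*

$$\varphi_\theta(y)=G\big((a_j\cdot y-\tfrac12|a_j|^2+E_j+\theta_j)_j,\,\eta\big)$$

*satisfies*

$$\varphi_\theta(y)=a_j\cdot y-\tfrac12|a_j|^2+E_j+\theta_j\qquad\text{on }B(a_j,3r), \tag{2.2}$$

$$\varphi_\theta-y\cdot\nabla\varphi_\theta+\tfrac12|\nabla\varphi_\theta|^2\le-c_0\qquad\text{on }\mathbb R^3. \tag{2.3}$$

*The functions $\nabla\varphi_\theta$ and $\varphi_\theta-y\cdot\nabla\varphi_\theta$ are bounded.*

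*Proof.* The $j$-th argument of $G$ minus the $i$-th equals

$$(a_j-a_i)\cdot(y-a_j)+\tfrac12|a_i-a_j|^2+E_j-E_i+\theta_j-\theta_i .$$

By (1.4), this is at least $2\eta$ on $B(a_j,3r)$ when $\eta$ and $r$ are small. Lemma 2.1(2) gives (2.2).

For fixed $y$ and almost every $\vartheta$, the maximum in the definition of $G$ is attained at a single index $j(\vartheta)$. Therefore

$$\nabla\varphi_\theta=\int a_{j(\vartheta)}\,\pi\,d\vartheta,\qquad\varphi_\theta-y\cdot\nabla\varphi_\theta\le-\frac12\int|a_{j(\vartheta)}|^2\,\pi\,d\vartheta+\max_jE_j+2\eta .$$

The same computation shows that both functions are bounded. Jensen's inequality gives (2.3) once $2\eta<-\max_jE_j$. ∎

## 3. Bounds on the force and almost monotonicity

Unless stated otherwise, $w$ is in this section an arbitrary solution with finite variance. For a glued function $\varphi$, put

$$V_\varphi(t)=t\int\varphi(x/t)\,\rho(t,x)\,dx .$$

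### 3.1. The force across an interface

**Lemma 3.1.** *We have $|\mathcal F[\Psi]|\lesssim\|\nabla^2\Psi\|_{L^\infty}$. If $\nabla\Psi(x)=\nabla\Psi(x')$ whenever $x\notin\Omega$ and $|x-x'|\le\ell$, then*

$$|\mathcal F[\Psi]|\lesssim\ell^{-2}\|\nabla\Psi\|_{L^\infty}+\|\nabla^2\Psi\|_{L^\infty}\,\rho(\Omega)^{7/6}.$$

*Proof.* The kernel of $\mathcal F$ is bounded by $\|\nabla^2\Psi\|_{L^\infty}/|x-x'|$, which gives the first claim.

For the second, the pairs with $|x-x'|>\ell$ contribute the first term. Any other pair contributes only if both of its points lie in $\Omega$. For those pairs we use (1.5) with $g=\rho\mathbf 1_\Omega$. ∎

### 3.2. Almost convexity

The following is the main estimate of the paper.

**Proposition 3.2.** *Let $\varphi$ be as in (2.1), with $|a_j|\le A$. If $1\le t_1<t_2<t_3$ and $t_2=(1-\lambda)t_1+\lambda t_3$, then*

$$V_\varphi(t_2)\le(1-\lambda)V_\varphi(t_1)+\lambda V_\varphi(t_3)+Ct_1^{-1/39}\,t_2 . \tag{3.1}$$

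*The constant $C$ depends only on $N$, $A$ and $C_*$.*

*Proof.* A glued function with $h>0$ is an average of glued functions with $h=0$ and the same slopes. Since (3.1) is stable under averaging, we may assume that $h=0$.

**Step 1: the penalized maximum.** Let $\ell=\ell(t)=t^{2/3}$, and let $\Lambda\ge1$ be a constant. For $\beta\in\mathbb R^N$ and $t\ge1$, define

$$\Psi_\beta(t,x)=G\big((a_j\cdot x+\beta_jt)_j,\ell(t)\big),\qquad F(t,\beta)=\int\Psi_\beta\,\rho\,dx,$$

$$Z(t)=\max_{\beta\in\mathbb R^N}\Big[F(t,\beta)-\frac{\Lambda t}2|\beta-c|^2\Big].$$

By Lemma 2.1, $|F(t,\beta)-F(t,c)|\le C_*t|\beta-c|$ and $|F(t,c)-V_\varphi(t)|\le C_*\ell$. The maximum is therefore attained in the ball $|\beta-c|\le2C_*/\Lambda$. It follows that $Z$ is continuous and that

$$|Z(t)-V_\varphi(t)|\lesssim t\,(t^{-1/3}+\Lambda^{-1}). \tag{3.2}$$

**Step 2: the mass near the interface.** Fix $t$ and a maximizer $\beta$, and let

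$$\Omega_R=\{x:\operatorname{gap}((a_j\cdot x+\beta_jt)_j)\le R\}.$$

Comparing $\beta$ with $\beta\pm(b/t)e_j$ gives

$$F\big(t,\beta+\tfrac bte_j\big)+F\big(t,\beta-\tfrac bte_j\big)-2F(t,\beta)\le\frac{\Lambda b^2}t .$$

Sum over $j$ and take $b=2(R+2\ell)$. By Lemma 2.1(3), the resulting left side is at least $\frac b2\rho(\Omega_R)$. Hence, for every $R>0$,

$$\rho(\Omega_R)\le\frac{4N\Lambda(R+2\ell)}t . \tag{3.3}$$

**Step 3: the second time derivative at a maximizer.** Keep $\beta$ fixed and apply (1.7) to $\Psi_\beta$ at the time $t$.

Since $G$ is convex and its first argument is linear in $(t,x)$, the matrix $\nabla^2_{t,x}\Psi_\beta$ is the sum of a nonnegative matrix and $\ell''\,\partial_\ell G\;dt\otimes dt$. Since $\mathbf T\ge0$, the first term of (1.7) is at least $-Ct^{-4/3}$. The second term is $O(\ell^{-3})=O(t^{-2})$.

For the force, take $R=(2+2A)\ell$. Suppose that $x\notin\Omega_R$ and $|x-x'|\le\ell$. Then the same argument of $G$ exceeds all the others by more than $2\ell$ at both $x$ and $x'$. By Lemma 2.1(2), $\nabla\Psi_\beta(x)=\nabla\Psi_\beta(x')$. Lemma 3.1 and (3.3) now give

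$$|\mathcal F[\Psi_\beta]|\lesssim t^{-4/3}+t^{-2/3}\big(\Lambda t^{-1/3}\big)^{7/6}.$$

Altogether, whenever $\beta$ is a maximizer at time $t$,

$$\partial_t^2F(t,\beta)\ge-C_0\Lambda^{7/6}t^{-19/18}, \tag{3.4}$$

with $C_0=C_0(N,A,C_*)>0$.

**Step 4: convexity.** Let $\Gamma(t)=Z(t)-20C_0\Lambda^{7/6}t^{17/18}$. Given $t>1$ and a maximizer $\beta$ at time $t$, consider the $C^2$ function

$$t'\longmapsto F(t',\beta)-\frac{\Lambda t'}2|\beta-c|^2-20C_0\Lambda^{7/6}(t')^{17/18}.$$

It lies below $\Gamma$ and touches it at $t'=t$. The penalty is linear in $t'$, and $20\cdot\frac{17}{18^2}>1$. So by (3.4), its second derivative at $t$ is strictly positive.

Consequently, $\Gamma$ minus an affine function has no interior local maximum. Being continuous, $\Gamma$ is convex.

Choose $\Lambda=t_1^{1/39}$. For $t\ge t_1$, (3.2) gives

$$|\Gamma(t)-V_\varphi(t)|\lesssim t\big(t^{-1/3}+\Lambda^{-1}+\Lambda^{7/6}t^{-1/18}\big)\lesssim t_1^{-1/39}\,t .$$

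This bound is linear in $t$, so (3.1) follows from the convexity of $\Gamma$. ∎

### 3.3. Almost monotonicity

For a glued function with $h>0$, let

$$B_\varphi(t;w)=\int\big[(\varphi-y\cdot\nabla\varphi)(y)\,\rho+\nabla\varphi(y)\cdot J\big]\,dx,\qquad y=x/t,$$

and write $B_\varphi(t)=B_\varphi(t;w(t))$. When the variance is finite, $B_\varphi=V_\varphi'$.

**Corollary 3.3.** *Every solution of (1.1), and every $H^1$ solution of (1.3), satisfies*

$$B_\varphi(t)\ge B_\varphi(T)-C(\varphi,C_*)\,T^{-1/78},\qquad t\ge T\ge1 .$$

*Proof.* Assume first that the variance is finite. The function $\Psi=t\varphi(x/t)$ has $\nabla_{t,x}^2\Psi=O(t^{-1})$ and $\Delta^2\Psi=O(t^{-3})$. By (1.7) and Lemma 3.1, $|V_\varphi''(t)|\lesssim1/t$.

Let $D[t,t']$ be the difference quotient of $V_\varphi$ over $[t,t']$. Let $t>T$ and $q=1+T^{-1/78}$. Applying (3.1) to the triples $(T,qT,qt)$ and $(T,t,qt)$, we find

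$$D[T,qT]\le D[T,qt]+CT^{-1/78},\qquad D[T,qt]\le D[t,qt]+CT^{-1/78}.$$

The bound on $V_\varphi''$ shows that $D[t',qt']=B_\varphi(t')+O(q-1)$ for every $t'\ge1$. Using this at $t'=T$ and $t'=t$ proves the claim.

For general $H^1$ data, approximate by data of finite variance. The flow and $B_\varphi$ are continuous in $H^1$, and the constant does not involve the variance. ∎

## 4. Asymptotic actions of large solutions

We now prove Theorem 1.3. The argument applies without change to solutions of (1.3) with finite variance.

Let $X(t)=\frac12\int|x|^2\rho\,dx$. Since $|X'|\le2\sqrt{X\mathcal K}$, we have

$$\sup_{t\ge1}\int|y|^2d\nu_t<\infty. \tag{4.1}$$

In this section, constants may also depend on this bound.

### 4.1. Weak convergence

Let $\varphi$ be a glued function. The quantity $n_\varphi(t)=\int\varphi\,d\nu_t=V_\varphi(t)/t$ is bounded. Let $n_\varphi^\infty$ be its lower limit as $t\to\infty$.

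In (3.1), take $t_1=\sqrt t$ and $t_2=t$, and let $t_3\to\infty$ along a sequence that realizes the lower limit. This gives

$$n_\varphi(t)\le n_\varphi^\infty+t^{-1/2}\big(n_\varphi(\sqrt t)-n_\varphi^\infty\big)+Ct^{-1/78}. \tag{4.2}$$

Hence $n_\varphi(t)$ converges.

By (4.1), the family $\nu_t$ is tight, and continuous functions of linear growth pass to the limit. All limit points therefore assign the same integral to each function $(e\cdot y-c)_+$, with $e\in\mathbb R^3$ and $c\in\mathbb R$. They have the same one-dimensional marginals, so they coincide by the Cramér–Wold theorem. Call the limit $\nu$. It has mass $M$ and a finite second moment.

### 4.2. Convergence of second moments

For dyadic $R\ge2$, let

$$g_R(y)=G\big((0,\pm y_1-4R,\pm y_2-4R,\pm y_3-4R),R\big).$$

This is a glued function with $N=7$ and $A=1$. By Lemma 2.1,

$$(|y|_\infty-4R)_+\le g_R(y)\le(|y|_\infty-2R)_+ . \tag{4.3}$$

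So (4.2) gives, uniformly in $R$,

$$n_{g_R}(t)\le\int g_R\,d\nu+Ct^{-1/78}. \tag{4.4}$$

We use this for $t\ge t_R:=R^{156}$.

For earlier times, apply (1.7) to the convex function $\Psi=tg_R(x/t)$. In Lemma 3.1 we may take $\ell=Rt$ and $\Omega=\{|x|_\infty>Rt\}$, and $\rho(\Omega)\lesssim R^{-2}$ by (4.1). Thus

$$V_{g_R}''\ge-C\big((Rt)^{-3}+(Rt)^{-2}+(Rt)^{-1}R^{-7/3}\big)\ge-C'R^{-2}t^{-1}.$$

The nonnegative function $V_{g_R}+C'R^{-2}t\log t$ is therefore convex on $[1,t_R]$. Bounding it by its chord gives

$$n_{g_R}(t)\le n_{g_R}(1)+n_{g_R}(t_R)+C'R^{-2}\log t_R,\qquad1\le t\le t_R .$$

Together with (4.4), this shows that

$$\sup_{t\ge1}\int g_R\,d\nu_t\le\int g_R\,d(\nu_1+\nu)+CR^{-2}\log R .$$

Multiply by $R$ and sum over dyadic $R\ge R_0$. By (4.3),

$$\sup_{t\ge1}\int_{|y|_\infty\ge8R_0}|y|^2d\nu_t\lesssim\int_{|y|_\infty\ge R_0}|y|^2\,d(\nu_1+\nu)+\frac{\log R_0}{R_0}.$$

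The right side tends to zero as $R_0\to\infty$. This proves part (1).

### 4.3. The potential energy

By part (1), $X(t)/t^2\to\mathcal K_\infty$. By (1.7), $X''=2\mathcal K-\mathcal W=2\mathcal H+\mathcal W$, which is bounded. Hence

$$X(t+bt)-X(t)=btX'(t)+O(b^2t^2).$$

Dividing by $bt^2$ and letting first $t\to\infty$ and then $b\to0$, we obtain $X'(t)/t\to2\mathcal K_\infty$. Integrating the formula for $X''$ gives part (2).

For part (3), split $\int_{x/t\in S}|U|\rho\,dx$ according to the size of $|x-x'|$.

- The pairs with $|x-x'|\le b$ contribute $O(b^{1/5})$, by Hölder's inequality and (1.6).
- The pairs with $|x-x'|\ge R$ contribute $O(1/R)$.
- The remaining pairs contribute at most $b^{-1}(\nu_t\otimes\nu_t)\{y\in S,\ |y-y'|\le R/t\}$.

Since $S$ is closed, the upper limit of the last quantity is at most $b^{-1}\sum_{a\in S}\nu(\{a\})^2=0$. Letting $b\to0$ and $R\to\infty$ proves the first claim.

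If $\nu$ has no atoms, then $\mathcal W\to0$. So $\mathcal K\to\mathcal H$, and $\mathcal H=\mathcal K_\infty$ by part (2). Finally,

$$\frac12\iint\Big|v-\frac xt\Big|^2f\,dxdv=\mathcal K-\frac{X'}t+\frac X{t^2}\longrightarrow\mathcal K_\infty-2\mathcal K_\infty+\mathcal K_\infty=0 .$$

This completes the proof of Theorem 1.3. ∎

## 5. Nonlinear analysis near a sum of ground states

### 5.1. Ground states

For (1.1), let $\mathcal C(f)=\frac k{k+1}\iint f^{1+1/k}$. For (1.3), let $\mathcal C=0$ and $\|u\|=\|u\|_{H^1}$. The functional $\mathcal J=\mathcal H+\mathcal C$ is conserved. Let $I(M)$ be its infimum over all states of mass $M$ and finite norm, with $f\ge0$ in the case of (1.1).

We use the following known facts. See [GR, Re] for (1.1), and [Li, Lio, CL] for (1.3).

- **(G1)** The infimum is finite and negative. By scaling, $I(M)=I(1)M^\gamma$, with $\gamma=\frac{7-2k}{3-2k}$ for (1.1) and $\gamma=3$ for (1.3).
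- **(G2)** There is a radial nonnegative minimizer $Q_M$, and it carries no current. It is unique up to translations, and up to constant phases for (1.3). Its Lagrange multiplier is $E(M)=I'(M)<0$.
- **(G3)** Every minimizing sequence has a subsequence that converges in $\|\cdot\|$ to a minimizer, after translations.

For (1.1), the compactness theorem in [GR] gives weak convergence in $L^{1+1/k}$ and convergence of $\mathcal W$. This implies (G3) as follows. The functionals $\mathcal K$ and $\mathcal C$ are weakly lower semicontinuous and their sum converges to its value at the minimizer, so each of them does. Uniform convexity gives strong convergence in $L^{1+1/k}$. Scheffé's lemma then gives convergence in the weighted $L^1$ norm.

For (1.1), put $\operatorname{dist}(f,z)=\|f-\mathcal R_z\|$. For (1.3), put

$$\operatorname{dist}(u,z)=\min_{\omega\in\mathbb R^N}\Big\|u-\sum_je^{i(a_j\cdot x+\omega_j)}Q_{M_j}(x-z_j)\Big\|_{H^1}.$$

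We record an elementary observation. Suppose that states $w_n$ obey the bounds (1.6) uniformly, that $\operatorname{dist}(w_n,z_n)\to0$, and that $t_n\to\infty$ and $z_{n,j}/t_n\to b_j$ with distinct $b_j$. Then, for every bounded continuous $g$,

$$\int g\Big(\frac x{t_n}\Big)\rho_n\to\sum_jM_jg(b_j),\qquad\int g\Big(\frac x{t_n}\Big)J_n\to\sum_jM_ja_jg(b_j), \tag{5.1}$$

$$\mathcal J(w_n)\to\sum_j\big(I(M_j)+\tfrac12M_j|a_j|^2\big). \tag{5.2}$$

Indeed, the norm controls $\rho$ and $J$ in $L^1$, and it controls $\mathcal W$ through (1.5). All cross terms vanish because the centers separate.

### 5.2. Localization

From now on we assume (1.4) and fix $\eta,r,c_0$ as in Lemma 2.2.

**Lemma 5.1.** *Let $w$ satisfy the bounds (1.6), and let $t$ be large. There are smooth functions $\chi_0,\dots,\chi_N\ge0$ with $\sum_\alpha\chi_\alpha^2=1$ and $|\nabla\chi_\alpha|\lesssim t^{-1/2}$ such that:*

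1. *For $j\ge1$, $\chi_j=1$ where $|y-a_j|\le r$, and $\chi_j=0$ where $|y-a_j|\ge2r$.*
2. *The pieces $w_\alpha=\chi_\alpha^2f$, respectively $w_\alpha=\chi_\alpha u$, have density $\chi_\alpha^2\rho$ and current $\chi_\alpha^2J$. They satisfy*
$$\mathcal J(w)\ge\sum_{\alpha=0}^N\mathcal J(w_\alpha)-Ct^{-1/2}.$$

*Proof.* Let $b=t^{-1/2}$. By the pigeonhole principle, there is $r_*\in[r,2r-3b]$ such that the union of shells

$$\Omega=\bigcup_j\{x:r_*\le|y-a_j|<r_*+3b\}$$

has $\rho(\Omega)\lesssim b$. Let $\chi_j$ pass from $1$ to $0$ as $|y-a_j|$ goes from $r_*+b$ to $r_*+2b$. There we take $\chi_j$ and $\chi_0$ to be the cosine and sine of a smooth angle.

The kinetic energies of the pieces add up to $\mathcal K(w)+\frac{\hbar^2}2\int\sum_\alpha|\nabla\chi_\alpha|^2\rho$. Also $\sum_\alpha\mathcal C(w_\alpha)\le\mathcal C(w)$. For the potential energy,

$$\mathcal W(w)-\sum_\alpha\mathcal W(w_\alpha)=\frac12\iint\Big(1-\sum_\alpha\chi_\alpha^2(x)\chi_\alpha^2(x')\Big)\frac{\rho(x)\rho(x')}{|x-x'|}\,dxdx' .$$

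The pairs with $|x-x'|>t^{1/2}$ contribute $O(t^{-1/2})$. For the other pairs, the integrand vanishes unless both points lie in $\Omega$. By (1.5), they contribute $O(b^{7/6})$. ∎

### 5.3. The bootstrap step

We locate the galaxies by means of

$$\mu_j(t)=\int\psi\Big(\frac xt-a_j\Big)\rho(t,x)\,dx,\qquad\psi(y)=\Big(1-\frac{|y|^2}{r^2}\Big)_+^2 .$$

Consider a sequence of solutions $w_n$ and times $T_n\to\infty$ such that, for some centers $z_n$,

$$\operatorname{dist}(w_n(T_n),z_n)\to0,\qquad z_{n,j}/T_n\to a_j. \tag{5.3}$$

For (1.1), assume also that $\|f_n\|_{L^\infty}\le L$. For large $n$, (1.6) then holds with a constant that depends only on $L$, the $M_j$ and the $a_j$.

**Proposition 5.2.** *There is $\sigma_0>0$, depending only on these parameters, with the following property. Suppose that $t_n\ge T_n$ and that $w_n$ satisfies $\mu_j(t_n)\ge M_j-\sigma_0$ for all $j$. Then, along a subsequence, there are centers $z'_n$ such that*

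$$\operatorname{dist}(w_n(t_n),z_n')\to0,\qquad z'_{n,j}/t_n\to a_j+y_j,\qquad|y_j|\le2r .$$

*Proof.* We drop the index $n$ and write $o(1)$ for quantities that tend to zero as $n\to\infty$.

**Step 1: the upper bound.** By (5.1), (5.2) and (2.2), for every $\theta\in\{-\eta,\eta\}^N$,

$$\mathcal J(w(T))-B_{\varphi_\theta}(T)=\sum_j\big[I(M_j)-(E_j+\theta_j)M_j\big]+o(1).$$

Conservation of $\mathcal J$ and Corollary 3.3 then give

$$\mathcal J(w(t))-B_{\varphi_\theta}(t)\le\sum_j\big[I(M_j)-(E_j+\theta_j)M_j\big]+o(1). \tag{5.4}$$

**Step 2: the galaxies.** Apply Lemma 5.1 to $w(t)$, and let $m_\alpha$ be the mass of $w_\alpha$. For $j\ge1$ we have $m_j\ge\mu_j(t)\ge M_j-\sigma_0$. The total mass is $\sum_jM_j+o(1)$. Hence

$$m_0+\sum_j|m_j-M_j|\le2N\sigma_0+o(1). \tag{5.5}$$

Since $B_{\varphi_\theta}$ is linear in $(\rho,J)$, it splits exactly over the pieces.

For $j\ge1$, let $\tilde w_j$ be $w_j$ seen in the frame moving with velocity $a_j$. That is, $\tilde w_j=w_j(x,v+a_j)$ for (1.1), and $\tilde w_j=e^{-ia_j\cdot x}w_j$ for (1.3). Put $D_j=\mathcal J(\tilde w_j)-I(m_j)\ge0$. By (2.2),

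$$\mathcal J(w_j)-B_{\varphi_\theta}(t;w_j)=D_j+I(m_j)-(E_j+\theta_j)m_j . \tag{5.6}$$

**Step 3: the remaining matter.** Since $\mathbf T\ge0$ for $w_0$, we have

$$\mathcal K(w_0)-\int\nabla\varphi_\theta\cdot J_0\ge-\frac12\int|\nabla\varphi_\theta|^2\rho_0 ,$$

where $\rho_0$ and $J_0$ are the density and current of $w_0$. With (2.3), this gives

$$\mathcal K(w_0)-B_{\varphi_\theta}(t;w_0)\ge c_0m_0 .$$

By Cauchy–Schwarz, the same quantity is also at least $\frac12\mathcal K(w_0)-Cm_0$. A convex combination of the two bounds shows that it is at least $2c_1(m_0+\mathcal K(w_0))$ for some $c_1>0$.

By (1.5), $\mathcal W(w_0)\lesssim m_0^{7/6}$. If $\sigma_0$ is small, (5.5) lets us absorb this term, and we obtain

$$\mathcal J(w_0)-B_{\varphi_\theta}(t;w_0)\ge c_1\big(m_0+\mathcal K(w_0)\big)+\mathcal C(w_0). \tag{5.7}$$

**Step 4: the choice of signs.** Choose $\theta$ so that $-\theta_j(m_j-M_j)=\eta|m_j-M_j|$ for each $j$. Since $E_j=I'(M_j)$, (5.5) with $\sigma_0$ small gives

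$$I(m_j)-I(M_j)-E_j(m_j-M_j)\ge-\tfrac\eta2|m_j-M_j| .$$

Combining this with Lemma 5.1, (5.4), (5.6) and (5.7), we arrive at

$$\sum_j\Big(D_j+\frac\eta2|m_j-M_j|\Big)+c_1\big(m_0+\mathcal K(w_0)\big)+\mathcal C(w_0)\le o(1).$$

**Step 5: compactness.** It follows that $\|w_0\|\to0$. Moreover, each $\tilde w_j$ becomes a minimizing sequence for $I(M_j)$ after multiplication by a factor that tends to $1$. By (G2) and (G3), along a subsequence, $\tilde w_j$ is $o(1)$-close to $Q_{M_j}$ translated by some $z_j'$, up to a phase. The support of $w_j$ forces $|z_j'/t-a_j|\le2r+o(1)$. We pass to a further subsequence along which $z_j'/t$ converges.

For (1.1), we have $f=\sum_\alpha w_\alpha$, and the proof is complete.

For (1.3), we have $u-\sum_\alpha w_\alpha=(1-\sum_\alpha\chi_\alpha)u$ and $|1-\sum_\alpha\chi_\alpha|\le\chi_0$. The $H^1$ norm of this difference is therefore $O(\|w_0\|+t^{-1/2})=o(1)$. ∎

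## 6. Main theorem and asymptotic behavior

The full result also covers the equation

$$i\partial_tu+\tfrac12\Delta u+|u|^{p-1}u=0\quad\text{on }\mathbb R^d,\qquad d\ge1,\quad1<p<1+\tfrac4d. \tag{6.1}$$

For this equation $\mathcal W=\frac2{p+1}\int|u|^{p+1}$, and $Q_M$, $E(M)$ and $\operatorname{dist}$ are defined as in Section 5.1.

**Theorem 6.1.** *Consider (1.1), (1.3) or (6.1). Let $N\ge2$, and let the masses $M_j$ and velocities $a_j$ satisfy (1.4). For all $\varepsilon,L>0$ there is $\delta>0$ such that the following holds. Suppose that*

$$T\ge1/\delta,\qquad\operatorname{dist}(w(T),z)\le\delta,\qquad|z_j-Ta_j|\le\delta T,$$

*and, in the case of (1.1), that $\|f(T)\|_{L^\infty}\le L$.*

1. *For every $t\ge T$ there is $z(t)$ with $\operatorname{dist}(w(t),z(t))\le\varepsilon$ and $|z_j(t)-ta_j|\le\varepsilon t$.*
2. *For (1.1), and for solutions of (1.3) with finite variance, the centers can be chosen so that each $z_j(t)/t$ converges to an atom of $\nu$.*

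This contains Theorem 1.2. Together with continuous dependence on bounded time intervals, it also shows that the hyperbolic multi-solitons of [KMR, Wu] are orbitally stable forward in time whenever their parameters satisfy (1.4).

### 6.1. Proof of Theorem 6.1

We treat (1.1) and (1.3) here. The changes needed for (6.1) are in Appendix A.

*Proof of part (1).* Suppose that the statement fails for some $\varepsilon$ and $L$. Then there are solutions $w_n$ as in (5.3), each of which violates the conclusion at some time.

Choose $0<\sigma<\min(\sigma_0,M_1,\dots,M_N)$ so small that

$$M_j\psi(y)\ge M_j-\sigma\quad\Longrightarrow\quad|y|\le\varepsilon/2. \tag{6.2}$$

By (5.1), $\mu_j(T_n)\to M_j$. We claim that, for large $n$,

$$\mu_j(t)>M_j-\sigma\qquad\text{for all }t\ge T_n\text{ and all }j. \tag{6.3}$$

Otherwise, along a subsequence, let $t_n>T_n$ be the first time at which (6.3) fails. We may assume that it fails for a fixed index $j$. Then $\mu_j(t_n)=M_j-\sigma$ and $\mu_j'(t_n)\le0$.

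Proposition 5.2 applies at the times $t_n$. By (5.1), $M_j\psi(y_j)=M_j-\sigma$, so that $0<|y_j|<r$. The continuity equation and (5.1) then give

$$t_n\mu_j'(t_n)=\int\nabla\psi(y-a_j)\cdot(J-y\rho)\,dx\longrightarrow-M_j\,y_j\cdot\nabla\psi(y_j)>0 .$$

This contradicts $\mu_j'(t_n)\le0$ and proves (6.3).

Now let $t_n$ be a time at which $w_n$ violates the conclusion. By (6.3), Proposition 5.2 applies again. Along a subsequence it provides centers with $\operatorname{dist}(w_n(t_n),z_n')\to0$. By (5.1), (6.2) and (6.3), the limits satisfy $|y_j|\le\varepsilon/2$. So the conclusion holds at $t_n$ for large $n$, a contradiction. ∎

*Proof of part (2).* We may assume that $\varepsilon$ is small. By Section 4, $\nu_t$ converges weakly to a measure $\nu$, whose mass is at most $\sum_iM_i+C\varepsilon$.

By part (1), every limit point of $z_j(t)/t$ lies within $\varepsilon$ of $a_j$, and is an atom of $\nu$ of mass at least $M_j-C\varepsilon$. If some $z_j(t)/t$ had two different limit points, $\nu$ would have mass at least $M_j+\sum_iM_i-C(N+1)\varepsilon$. This is impossible for small $\varepsilon$. ∎

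## Appendix A. Power nonlinearities

We prove Theorem 6.1(1) for (6.1). Solutions are global and bounded in $H^1$ in terms of their mass and energy [Ca], and this bound replaces (1.6). Properties (G1)–(G3) hold with $\gamma=1+\frac{2(p-1)}{4-d(p-1)}$; see [CL, Kw]. Identity (1.7) holds with

$$\mathcal F[\Psi]=\frac{p-1}{p+1}\int\Delta\Psi\,|u|^{p+1}dx,$$

so that $|\mathcal F[\Psi]|\lesssim\|\nabla^2\Psi\|_{L^\infty}$ as before. Section 2 does not depend on the dimension. The form of the interaction was used in three further places.

### A.1. Almost convexity

We prove (3.1) with $1/39$ replaced by another positive exponent. The constant may now also depend on bounds for $|c|$ and $h$, which is enough for Corollary 3.3.

Steps 1 and 2 in the proof of Proposition 3.2 are unchanged. Let $t\ge2$ be an integer, let $\beta$ be a maximizer at time $t$, and let $\ell=t^{2/3}$. Then $|\beta|\lesssim1$. For $|t'-t|\le1$, the function $\Delta\Psi_\beta(t')$ is $O(\ell^{-1})$ and is supported in the set $\Omega_{C\ell}$ defined at time $t$.

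The gap is Lipschitz in $x$. So there is a smooth cutoff $\chi$, equal to $1$ on $\Omega_{C\ell}$ and supported in $\Omega_{C'\ell}$, with $|\nabla\chi|+|\Delta\chi|\lesssim\ell^{-1}$. By (3.3), the function $g=\chi u$ satisfies

$$\|g(t)\|_{L^2}^2\lesssim\Lambda t^{-1/3},\qquad i\partial_tg+\tfrac12\Delta g+|u|^{p-1}g=\nabla\chi\cdot\nabla u+\tfrac12(\Delta\chi)u .$$

The right side of the equation is $O(\ell^{-1})$ in $L^2$.

Let $q=\frac{4(p+1)}{d(p-1)}$. The pair $(q,p+1)$ is Strichartz admissible, and $q>p+1$. On a time interval of length $\tau$, Hölder's inequality and the $H^1$ bound give

$$\big\||u|^{p-1}g\big\|_{L^{q'}L^{(p+1)'}}\lesssim\tau^{1-2/q}\|g\|_{L^qL^{p+1}} .$$

Applying the Strichartz estimates [Ca] on a bounded number of short intervals, we obtain

$$\int_{t-1}^{t+1}\!\!\int|g|^{p+1}\,dxdt'\lesssim\big(\Lambda t^{-1/3}\big)^{(p+1)/2}.$$

The other terms of (1.7) are bounded below as before. With $\kappa=\min\{\frac{p-1}6,\frac13\}$, we conclude that

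$$Z(t+1)+Z(t-1)-2Z(t)\ge\int_{-1}^1(1-|s|)\,\partial_t^2F(t+s,\beta)\,ds\ge-C\Lambda^{(p+1)/2}t^{-1-\kappa}.$$

Thus $Z(t)-C''\Lambda^{(p+1)/2}t^{1-\kappa}$ is convex on the positive integers when $C''$ is large. Its piecewise affine interpolant $\Gamma$ is convex on $[1,\infty)$. Since $V_\varphi$ is Lipschitz, (3.2) gives

$$|\Gamma(t)-V_\varphi(t)|\lesssim t\big(\Lambda^{-1}+\Lambda^{(p+1)/2}t^{-\kappa}\big).$$

Taking $\Lambda=t_1^{2\kappa/(p+3)}$ proves (3.1) with exponent $\frac{2\kappa}{p+3}$. Corollary 3.3 follows with exponent $\frac\kappa{p+3}$.

### A.2. Localization

In Lemma 5.1, the potential energy error is at most a multiple of $\int_\Omega|u|^{p+1}$. This tends to zero as $t\to\infty$, by interpolation between $\rho(\Omega)\lesssim t^{-1/2}$ and the Sobolev bound in $L^{2+4/d}$. Only the fact that the error is $o(1)$ was used afterwards.

### A.3. The remaining matter

In Step 3 of Proposition 5.2, the Gagliardo–Nirenberg inequality with $\zeta=d(p-1)/4<1$ gives

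$$\mathcal W(w_0)\lesssim m_0^{\frac{p+1}2-\zeta}\,\mathcal K(w_0)^\zeta\le m_0^{\frac{p-1}2}\big(m_0+\mathcal K(w_0)\big).$$

Hence (5.7) still holds when $\sigma_0$ is small. The rest of Section 5 and the proof of Theorem 6.1(1) are unchanged. ∎
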